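\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}

\title{Private information retrieval against collusion\\ with $\mathrm{poly}(\log\log N)$ servers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{$t$-private information retrieval}, a client reads one bit of an $N$-bit database held by several servers, and no $t$ of the servers together learn anything about which bit was read. The classical schemes reach communication polylogarithmic in $N$ with $O(t\log N/\log\log N)$ servers.

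In this paper, we show that for every fixed $t$, polylogarithmic communication is possible with $O\big((\log\log N)^{\lceil\log_2(t+1)\rceil}\big)$ servers. The scheme has one round, perfect privacy and perfect correctness, and each server answers with a single bit. More generally, a polynomial of degree $s$ over $\F_2$ can be evaluated $t$-privately by a number of servers polylogarithmic in $s$, with queries of polynomial length. As an application, we obtain $t$-private distributed point functions with polylogarithmic keys and $\mathrm{poly}(\log\log N)$ servers.
\end{abstract}

\section{Introduction}

All logarithms have base $2$, and $[n]=\{1,\ldots,n\}$. For a vector $x$ and a set $S$ of its coordinates, $x_S$ denotes the product $\prod_{i\in S}x_i$. A function $\F_2^n\to\F_2$ is identified with the unique multilinear polynomial that represents it, and $\cP(n,s)$ is the space of such polynomials of degree at most $s$. A database of $N=2^n$ bits is thus an element of $\cP(n,n)$.

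Private information retrieval (PIR) was introduced by Chor, Goldreich, Kushilevitz and Sudan~\cite{CGKS}. We work with the following restricted form of it.

\begin{definition}\label{defn:scheme}
A \emph{$t$-private scheme} for $\cP(n,s)$ with $k$ servers and query length $\ell$ consists of a random string $\rho$, query maps $q_j(x,\rho)\in\F_2^\ell$, and linear maps $f\mapsto a_j^f$ from $\cP(n,s)$ to $\cP(\ell,s)$, for $j\in[k]$, with the following two properties.
\begin{enumerate}
\item For all $f\in\cP(n,s)$, all $x\in\F_2^n$ and all values of $\rho$,
\[f(x)=\sum_{j=1}^k a_j^f\big(q_j(x,\rho)\big).\]
\item For every $C\subseteq[k]$ with $|C|\le t$, the distribution of $\big(q_j(x,\rho)\big)_{j\in C}$ does not depend on $x$.
\end{enumerate}
\end{definition}

The client sends $q_j(x,\rho)$ to server $j$, receives one bit from each server, and adds these bits. The total communication is $k(\ell+1)$. The bound on the degree of $a_j^f$ is not part of the usual definition of PIR. We include it because it lets us compose schemes without loss.

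How many servers are needed if the communication is to be polylogarithmic in $N$? The classical approach~\cite{BFKR, CGKS} writes the database as a polynomial of degree $s$ and interpolates it along a random curve of degree $t$, which takes $st+1$ servers. With polylogarithmically many variables, the degree must be $\Omega(\log N/\log\log N)$, and this is attainable. Hence $O(t\log N/\log\log N)$ servers suffice. Derivatives save a constant factor~\cite{WY}.

Much later work has concerned a fixed number of servers. The schemes based on matching vectors~\cite{Yek, Efr, DG, GR} have subpolynomial communication, but it is still $2^{(\log N)^{\Omega(1)}}$. Very recently, Ball, Podolskii and Prior introduced a different method and came much closer.

\begin{theorem}[Ball--Podolskii--Prior~\cite{BPP}]\label{thm:bpp}
There is a one-round two-server PIR protocol with perfect privacy against each server, perfect correctness, and total communication $2^{O((\log\log N)^2)}$.
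\end{theorem}

They ask whether a larger number of servers can be used to improve this bound~\cite[Section 1.4]{BPP}. Our main result is that $\mathrm{poly}(\log\log N)$ servers bring the communication down to polylogarithmic, even if any fixed number of them collude.

\begin{theorem}\label{thm:pir}
Let $t\ge1$ be fixed. For $N$-bit databases there is a one-round PIR protocol with perfect correctness and perfect privacy against any $t$ servers which uses
\[O\big((\log\log N)^{\lceil\log(t+1)\rceil}\big)\]
servers, queries of $O\big((\log N\log\log N)^{2t}\big)$ bits, and one-bit answers.
\end{theorem}

For example, $O((\log\log N)^2)$ servers suffice against any three colluding servers. To our knowledge, no published protocol has polylogarithmic communication and $o(\log N/\log\log N)$ servers, for any $t\ge1$. Theorem~\ref{thm:pir} is the case $s=n$ of the following statement, in which the number of servers does not depend on the number of variables.

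\begin{theorem}\label{thm:main}
Let $n,s,t$ be positive integers. Then $\cP(n,s)$ has a $t$-private scheme with at most
\[(6\log s+2)^{\lceil\log(t+1)\rceil}\]
servers and query length at most $\big((12\log s+2)\,n\big)^{2t}$.
\end{theorem}

These results fall short of two natural goals. They do not give polylogarithmic communication with a constant number of servers. Also, the number of servers is not linear in $t$, as it is in the classical scheme, and the communication is polylogarithmic only when $t$ is fixed. We bound communication only, and make no claim about the running time of the servers.

The strategy of the proof comes from~\cite{BPP}. A server receives a masked copy of the index together with masked products, and uses them to cancel the terms of high degree. The cancellation relies on a homogenized polynomial that is flat at the hidden point. We change two things. First, we obtain flatness from the decoder of a binary linear code, so that we can work over $\F_2$ and do not need their correlation lemma. Second, each reduction of the degree is carried out by a new server, which is told all of the earlier masks. In~\cite{BPP} the earlier masks must themselves be masked, and the queries grow by a factor polynomial in $n$ at each stage. Here they grow by an additive $n^2+n$.

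Section 2 contains the degree reduction. In Section 3 we recall a composition of Barkol, Ishai and Weinreb~\cite{BIW} that increases the privacy threshold, and in Section 4 we construct the schemes.

\section{Degree reduction with a linear code}

\subsection{Background on codes and decoders}

We need one instance of the Gilbert--Varshamov bound. The \emph{distance} of an injective linear map is the least Hamming distance between the images of two different vectors. We take it to be infinite if the domain is the zero space.

\begin{lemma}\label{lem:gv}
Let $r\ge0$ be an integer, and let $R$ and $T$ be finite sets with $|R|\le r$ and $|T|\ge8r$. Then there is an injective linear map $c:\F_2^R\to\F_2^T$ of distance at least $2r+1$.
\end{lemma}

\begin{proof}
Let $h=|T|$. We choose the images of the basis vectors one at a time. At each step, it suffices to find a vector at distance more than $2r$ from the span of the earlier choices. This span has fewer than $2^r\le2^{h/8}$ elements. Since $2r\le h/4$, a Hamming ball of radius $2r$ has at most $2^{H(1/4)h}$ elements, where $H$ is the binary entropy function. As $H(1/4)<7/8$, the balls around the span do not cover $\F_2^T$.
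\end{proof}

A decoder for such a code is constant near each codeword. The next lemma turns this property into a cancellation. We write $[y=y']$ for $1$ if $y=y'$ and $0$ otherwise.

\begin{lemma}\label{lem:flat}
Let $z\in\F_2^T$, and let $\varphi:\F_2^T\to\F_2$ be constant on the Hamming ball of radius $r$ around $z$. For $F\subseteq T$, let $\sigma_F(z)$ be the sum of $\varphi(y)$ over all $y$ that agree with $z$ outside $F$. Then, for all $u,b\in\F_2^T$,
\[\sum_{y\in\F_2^T}\varphi(y)\prod_{i\in T}\big(b_i+u_i[y_i=z_i]\big)=\varphi(z)\,u_T+\sum_{\substack{F\subseteq T\\ |F|>r}}\sigma_F(z)\,b_F\,u_{T\setminus F}.\]
\end{lemma}

\begin{proof}
Expand each product, and let $F$ be the set of factors from which $b_i$ is taken. The left-hand side becomes $\sum_{F\subseteq T}\sigma_F(z)\,b_F\,u_{T\setminus F}$. We have $\sigma_\emptyset(z)=\varphi(z)$. If $1\le|F|\le r$, then all $2^{|F|}$ words contributing to $\sigma_F(z)$ lie in the ball. Therefore $\sigma_F(z)=2^{|F|}\varphi(z)=0$.
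\end{proof}

\subsection{Cancelling the terms of high degree}

A \emph{mask} is a pair $\mu=(\alpha,B)$ with $\alpha\in\F_2^n$ and $B\in\F_2^{n\times n}$. For $x\in\F_2^n$, define $\tau(x,\mu)=(u,V)$ by
\begin{equation}\label{eqn:tau}
u=x+\alpha,\qquad V_{ij}=B_{ij}+u_i\alpha_j\quad(i,j\in[n]).
\end{equation}
For fixed $x$, the map $\mu\mapsto\tau(x,\mu)$ is a bijection, since $u$ determines $\alpha$ and then $V$ determines $B$. In particular, $\tau(x,\mu)$ is uniformly distributed when $\mu$ is.

\begin{proposition}\label{prop:reduce}
Let $s\ge1$ and $s'=s-\lfloor s/9\rfloor-1$. For every $S\subseteq[n]$ with $|S|\le s$, there are polynomials $A_S(u,V)$ and $E_S(x,\mu)$ such that
\begin{equation}\label{eqn:split}
x_S=A_S\big(\tau(x,\mu)\big)+E_S(x,\mu)\qquad\text{for all $x$ and $\mu$}.
\end{equation}
Both polynomials have total degree at most $|S|$, and $E_S$ has degree at most $s'$ in the variables $x$.
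\end{proposition}

\begin{proof}
Put $r=\lfloor s/9\rfloor$, and call a set $T\subseteq S$ \emph{large} if $|T|\ge s-r$. With $u=x+\alpha$, we have
\begin{equation}\label{eqn:expand}
x_S=\sum_{T\subseteq S}u_T\,\alpha_{S\setminus T}.
\end{equation}
We cancel the terms with large $T$ one at a time.

Fix a large $T$ and let $R=S\setminus T$. Then $|R|\le r$ and $|T|\ge8r$, so Lemma~\ref{lem:gv} gives a linear map $c=(c_i)_{i\in T}:\F_2^R\to\F_2^T$ of distance at least $2r+1$. Define $\varphi:\F_2^T\to\F_2$ by
\[\varphi(y)=\begin{cases}\prod_{j\in R}w_j,&\text{if $y$ is within distance $r$ of $c(w)$ for some $w\in\F_2^R$},\\ 0,&\text{otherwise}.\end{cases}\]
The vector $w$ is unique if it exists, so $\varphi$ is well defined. It is constant on the ball of radius $r$ around each codeword.

For $i\in T$, let $V_i|_R=(V_{ij})_{j\in R}$, and define $B_i|_R$ and $\alpha|_R$ in the same way. Set
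\[A_{S,T}(u,V)=\sum_{y\in\F_2^T}\varphi(y)\prod_{i\in T}\Big(c_i(V_i|_R)+(1+y_i)\,u_i\Big).\]
Each factor is a linear form in $(u,V)$, so $A_{S,T}$ has degree at most $|T|\le|S|$.

Now substitute $(u,V)=\tau(x,\mu)$, and write $z=c(\alpha|_R)$ and $b_i=c_i(B_i|_R)$. By \eqref{eqn:tau} and the linearity of $c_i$,
\[c_i(V_i|_R)+(1+y_i)u_i=b_i+u_i(z_i+1+y_i)=b_i+u_i[y_i=z_i].\]
Since $\varphi(z)=\alpha_R$, Lemma~\ref{lem:flat} gives
\begin{equation}\label{eqn:oneterm}
A_{S,T}\big(\tau(x,\mu)\big)=u_T\,\alpha_R+E_{S,T}(x,\mu),\qquad\text{where}\quad E_{S,T}=\sum_{\substack{F\subseteq T\\|F|>r}}\sigma_F(z)\,b_F\,u_{T\setminus F}.
\end{equation}

Consider one summand of $E_{S,T}$. The factor $\sigma_F(z)$ is a function of the $|R|$ bits $\alpha|_R$, so it has degree at most $|R|$. The factor $b_F$ is a product of $|F|$ linear forms in $B$, and $u_{T\setminus F}$ is a product of $|T|-|F|$ linear forms in $(x,\alpha)$. Hence the total degree is at most $|R|+|T|=|S|$. The degree in $x$ is at most $|T|-|F|\le s-r-1=s'$.

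Finally, let
\[A_S=\sum_{T\text{ large}}A_{S,T},\qquad E_S=\sum_{T\text{ large}}E_{S,T}+\sum_{T\text{ not large}}u_T\,\alpha_{S\setminus T},\]
where $T$ ranges over subsets of $S$. Equations \eqref{eqn:expand} and \eqref{eqn:oneterm} imply \eqref{eqn:split}, as the characteristic is $2$. A term $u_T\,\alpha_{S\setminus T}$ with $T$ not large has total degree at most $|S|$ and degree $|T|\le s'$ in $x$. Reducing a polynomial to multilinear form increases neither degree, which completes the proof.
\end{proof}

\section{Composition and the privacy threshold}

The work of one server in a scheme is to evaluate a polynomial at a point known to the client. The server can therefore be replaced by a group of servers that evaluate this polynomial privately. This method of increasing the privacy threshold is due to Barkol, Ishai and Weinreb~\cite{BIW}. We include a proof in the setting of Definition~\ref{defn:scheme}.

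\begin{lemma}\label{lem:compose}
Suppose that $\cP(n,s)$ has a $t_1$-private scheme with $k_1$ servers and query length $\ell_1$, and that $\cP(\ell_1,s)$ has a $t_2$-private scheme with $k_2$ servers and query length $\ell_2$. Then $\cP(n,s)$ has a $\big((t_1+1)(t_2+1)-1\big)$-private scheme with $k_1k_2$ servers and query length $\ell_2$.
\end{lemma}

\begin{proof}
Denote the first scheme by $(\rho,q_i,a_i)$ and the second by $(\rho',q'_j,a'_j)$. Index the new servers by $[k_1]\times[k_2]$. The client samples $\rho$ and independent copies $\rho'_1,\ldots,\rho'_{k_1}$ of $\rho'$, and sends server $(i,j)$ the query
\[q'_j\big(q_i(x,\rho),\rho'_i\big).\]
This server answers as server $j$ of the second scheme would for the polynomial $a_i^f\in\cP(\ell_1,s)$. Its answer polynomial lies in $\cP(\ell_2,s)$ and is linear in $f$. The answers in row $i$ sum to $a_i^f(q_i(x,\rho))$, so all of the answers sum to $f(x)$.

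Let $C$ be a set of fewer than $(t_1+1)(t_2+1)$ servers. Let $I$ be the set of rows containing more than $t_2$ members of $C$, so that $|I|\le t_1$. Conditionally on $\rho$, the queries in different rows are independent. For $i\notin I$, the privacy of the second scheme shows that the queries seen by $C$ in row $i$ have a distribution depending on neither $x$ nor $\rho$. For $i\in I$, their distribution depends only on $q_i(x,\rho)$. Thus the view of $C$ can be generated from $(q_i(x,\rho))_{i\in I}$ and independent randomness. By the privacy of the first scheme, its distribution does not depend on $x$.
\end{proof}

\section{Constructions of private schemes with few servers}

We first apply Proposition~\ref{prop:reduce} repeatedly, using one server for each application.

\begin{proposition}\label{prop:chain}
For every $s\ge1$ there is a positive integer $L\le6\log s+1$ such that, for every $n\ge1$, the space $\cP(n,s)$ has a $1$-private scheme with $L+1$ servers and query length $L(n^2+n)$.
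\end{proposition}

\begin{proof}
Let $s_0=s$, and let $s_j=s_{j-1}-\lfloor s_{j-1}/9\rfloor-1$ as long as $s_{j-1}\ge1$. Then $0\le s_j<\frac89s_{j-1}$. Let $L$ be the index with $s_L=0$. Since $(9/8)^6>2$, we have $L\le6\log s+1$.

Given $f\in\cP(n,s)$, we define polynomials $g_j(x,\mu_1,\ldots,\mu_j)$ for $0\le j\le L$, where each $\mu_i$ is a mask. The polynomial $g_j$ will have total degree at most $s$ and degree at most $s_j$ in $x$. Set $g_0=f$. Having defined $g_{j-1}$, write
\[g_{j-1}=\sum_{|S|\le s_{j-1}}h_S(\mu_1,\ldots,\mu_{j-1})\,x_S,\qquad\deg h_S\le s-|S|.\]
Take $A_S$ and $E_S$ from Proposition~\ref{prop:reduce}, applied with $s_{j-1}$ in place of $s$, and put
\begin{align*}
a_j^f(\mu_1,\ldots,\mu_{j-1},u,V)&=\sum_{|S|\le s_{j-1}}h_S(\mu_1,\ldots,\mu_{j-1})\,A_S(u,V),\\
g_j(x,\mu_1,\ldots,\mu_j)&=\sum_{|S|\le s_{j-1}}h_S(\mu_1,\ldots,\mu_{j-1})\,E_S(x,\mu_j).
\end{align*}
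Both polynomials depend linearly on $f$ and have total degree at most $s$, and $g_j$ has degree at most $s_j$ in $x$. By \eqref{eqn:split},
\begin{equation}\label{eqn:telescope}
g_{j-1}(x,\mu_1,\ldots,\mu_{j-1})=a_j^f\big(\mu_1,\ldots,\mu_{j-1},\tau(x,\mu_j)\big)+g_j(x,\mu_1,\ldots,\mu_j).
\end{equation}
As $s_L=0$, the polynomial $g_L$ does not involve $x$. We set $a_{L+1}^f(\mu_1,\ldots,\mu_L)=g_L$.

The client chooses independent uniform masks $\mu_1,\ldots,\mu_L$ and sends
\[q_j=\big(\mu_1,\ldots,\mu_{j-1},\tau(x,\mu_j)\big)\quad(1\le j\le L),\qquad q_{L+1}=(\mu_1,\ldots,\mu_L).\]
Summing \eqref{eqn:telescope} over $1\le j\le L$ gives $f(x)=\sum_{j=1}^{L+1}a_j^f(q_j)$. For each fixed $x$, the string $\tau(x,\mu_j)$ is uniform and independent of $\mu_1,\ldots,\mu_{j-1}$. Hence every single query is uniformly distributed. Padding the queries with zeros to length $L(n^2+n)$ finishes the construction.
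\end{proof}

Any two servers in this scheme can recover $x$, because the later one knows the mask applied to the query of the earlier one. However, the answers have degree at most $s$, and $L$ does not depend on the number of variables. The scheme can therefore be composed with itself at the same cost in servers each time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be as in Proposition~\ref{prop:chain}. Define $\ell_0=n$ and $\ell_{i+1}=L(\ell_i^2+\ell_i)$. We claim that for every $i\ge1$, the space $\cP(n,s)$ has a $(2^i-1)$-private scheme with $(L+1)^i$ servers and query length $\ell_i$. For $i=1$ this is Proposition~\ref{prop:chain}. To pass from $i$ to $i+1$, apply Lemma~\ref{lem:compose}, taking as the second scheme the one that Proposition~\ref{prop:chain} provides for $\cP(\ell_i,s)$.

Now let $m=\lceil\log(t+1)\rceil$, so that $t+1\le2^m\le2t$. The scheme with $i=m$ is $t$-private and has $(L+1)^m\le(6\log s+2)^m$ servers. Since $2L\ell_{i+1}\le(2L\ell_i)^2$, its query length satisfies
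\[\ell_m\le(2Ln)^{2^m}\le\big((12\log s+2)\,n\big)^{2t}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pir}]
Pad the database with zeros to length $2^n$, where $n=\lceil\log N\rceil$, and apply Theorem~\ref{thm:main} with $s=n$.
\end{proof}

A \emph{$t$-private distributed point function} over $\F_2$ on a domain $[N]$ splits a secret point $x\in[N]$ into $k$ keys. Each key determines a vector in $\F_2^N$, these vectors sum to the unit vector at $x$, and any $t$ keys are independent of $x$. The information-theoretic version of this notion is studied in~\cite{BGIK}.

\begin{corollary}\label{cor:dpf}
For every fixed $t\ge1$, there is a perfectly $t$-private distributed point function over $\F_2$ on $[N]$ with $O\big((\log\log N)^{\lceil\log(t+1)\rceil}\big)$ keys, each of length $O\big((\log N\log\log N)^{2t}\big)$.
\end{corollary}

\begin{proof}
Use the queries of the scheme in Theorem~\ref{thm:pir} as keys. Let $\delta_y$ be the database whose only nonzero bit is at $y$. The vector determined by the $j$th key $q_j$ has entry $a_j^{\delta_y}(q_j)$ at position $y$. These entries sum over $j$ to $\delta_y(x)$.
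\end{proof}

It remains open whether $O(t\log\log N)$ servers suffice for $t$-private retrieval with polylogarithmic communication, already for $t=2$.

\end{document}
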